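\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathscr N}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\sq}[1]{\Big\|\Big(#1\Big)^{1/2}\Big\|}

\begin{document}

\title[Atomic decompositions on Siegel domains]{Atomic decompositions and unconditional structure of holomorphic Hardy spaces on Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Siegel domains over semialgebraic cones have holomorphic Hardy spaces with an atomic decomposition. If the cone is polyhedral, we construct one for every Hermitian form and every $0<p<\infty$. If the boundary of the dual cone is curved somewhere, we prove that for $1\le p<\infty$, $p\ne2$, the space $H^p$ is not isomorphic to a complemented subspace of any Banach lattice. Hence it has no unconditional expansion of any kind. In particular, on an irreducible symmetric domain of rank at least two, $H^p$ has no unconditional basis and is isomorphic neither to $L^p$ nor to the Hardy space of a polydisc. The $L^p$ Paley--Wiener space of the Euclidean ball in dimension at least two has no unconditional basis either. The proof combines Grothendieck's inequality, Besicovitch sets and uniqueness theorems for holomorphic functions.
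\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^m$ be an open convex cone containing no line. Let $\Psi:\C^n\times\C^n\to\C^m$ be a Hermitian form such that $\Psi(z):=\Psi(z,z)\in\overline\Omega\setminus\{0\}$ for $z\neq0$. These data define the {\it Siegel domain}
\[
\D:=\{(z,w)\in\C^n\times\C^m;\ \operatorname{Im}w-\Psi(z)\in\Omega\}.
\]
Tube domains correspond to $n=0$. A holomorphic function $F$ on $\D$ belongs to the {\it Hardy space} $H^p(\D)$ when
\[
\|F\|_p^p:=\sup_{y\in\Omega}\int_{\C^n\times\R^m}|F(z,t+i\Psi(z)+iy)|^p\,dz\,dt<\infty .
\]
The Shilov boundary of $\D$ is the nilpotent group $\N=\C^n\times\R^m$ with the law
\[
(z,t)(z',t')=(z+z',\,t+t'+2\operatorname{Im}\Psi(z,z')).
\]
Taking boundary values identifies $H^p(\D)$ with a closed subspace of $L^p(\N)$. We denote the open dual cone by $\Omega^*$. For $\lambda\in\R^m$ we define the Hermitian matrix $A_\lambda$ by $A_\lambda[z]:=\langle A_\lambda z,z\rangle=\lambda\cdot\Psi(z)$.

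On the disc and the ball, Hardy functions can be expanded in simple building blocks, with a norm that depends only on the size of the coefficients. Even $H^1$ has an unconditional basis, by Maurey \cite{Ma} and Wojtaszczyk \cite{Wo}. Domains with non-smooth boundary call for multi-parameter analysis \cite{CF}. Nagel--Ricci--Stein \cite{NRS} introduced flag kernels for tubes over polyhedral cones and for diagonal Hermitian forms. Wang--Wu obtained holomorphic atoms on the product of two Siegel upper half spaces \cite{WW1}. They then built a flag-like Hardy space theory on the Shilov boundaries of a family of domains over $\R^2_+$ \cite{WW2}, as a step towards general Siegel domains. Fu--Grafakos--Wang--Wu \cite{FGWW} characterized $H^1$ on tubes over polyhedral cones by maximal and square functions.

We ask how far such a theory can be extended. So as not to prejudge the shape of the building blocks, we use a very weak definition. We say that $H^p(\D)$ has an {\it unconditional atomic decomposition} if there are functions $\Theta_j\in H^p(\D)$ and continuous linear functionals $c_j$ such that
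\begin{equation}\label{eq:uad}
F=\sum_jc_j(F)\,\Theta_j\qquad\text{unconditionally, for every }F\in H^p(\D).
\end{equation}
This includes all unconditional bases and all wavelet-type frames.

\begin{thm}\label{thm:main}
Suppose that $\Omega$ is semialgebraic, and let $1\le p<\infty$, $p\neq2$. The following are equivalent.
\begin{enumerate}
\item $\Omega$ is polyhedral.
\item $H^p(\D)$ has an unconditional atomic decomposition.
\item $H^p(\D)$ is isomorphic to a complemented subspace of a Banach lattice.
\end{enumerate}
\end{thm}

So the answer depends neither on $\Psi$ nor on $p$. The principal implication is $(3)\Rightarrow(1)$, and it only needs local information on the cone. Call an open convex set {\it curved} if some relatively open part of its boundary is a $C^2$ hypersurface whose second fundamental form is not identically zero.

\begin{thm}\label{thm:no}
Let $1\le p<\infty$, $p\ne2$. If $\Omega^*$ is curved, then $H^p(\D)$ is not isomorphic, even as a real Banach space, to a complemented subspace of a Banach lattice.
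\end{thm}

\begin{cor}\label{cor:hom}
Let $\D$ be an affinely homogeneous Siegel domain that is not a product of Siegel upper half spaces (half planes included), and let $1\le p<\infty$, $p\ne2$. Then $H^p(\D)$ has no unconditional basis. It is not isomorphic to a complemented subspace of any $L^p$ space, nor to the Hardy space of a product of Siegel upper half spaces.
\end{cor}

This covers every irreducible symmetric domain of rank at least two, whether or not it is of tube type. The Cayley transform identifies $H^p(\D)$ with the Hardy space of the bounded realization (cf. \cite{Va}). The method also applies to band-limited functions.

\begin{thm}\label{thm:PW}
Let $K\subset\R^m$ be a curved open convex set, for instance a ball with $m\geq2$, and let $1\le p<\infty$, $p\neq2$. Then $\{f\in L^p(\R^m);\ \operatorname{supp}\hat f\subset\overline K\}$ is not isomorphic to a complemented subspace of a Banach lattice. In particular it has no unconditional basis and is not isomorphic to $\ell^p$.
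\end{thm}

The closest earlier results concern projections. Fefferman \cite{Fe} proved that the ball multiplier is unbounded on $L^p$ for $p\neq2$. B\'ekoll\'e--Bonami \cite{BB} deduced the same for the Cauchy--Szeg\H o projection of irreducible symmetric domains of tube type and higher rank; see also \cite{BG,CP}. Such results describe the position of $H^p$ inside $L^p$ and do not exclude \eqref{eq:uad}. Indeed, $H^1$ of the disc is uncomplemented in $L^1$ and has an unconditional basis. Theorems \ref{thm:no} and \ref{thm:PW} concern the Banach space itself. We know of no earlier result of this kind, even for the Lie ball or for the Paley--Wiener space of the disc.

For polyhedral cones the decomposition is explicit and holds for all exponents. Its building blocks are indexed by a countable family $\mathfrak R$ of subsets of $\N$, which we call {\it shards} as in \cite{WW2}. For a sequence $b=(b_R)_{R\in\mathfrak R}$ put
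\[
s(b):=\Big(\sum_R|b_R|^2\one_R\Big)^{1/2}.
\]
An {\it atom} is a function $\sum_Rb_R\Theta_R$ for which there is an open set $U\subset\N$ of finite measure with
\[
b_R=0\ \text{ unless }R\subset U,\qquad \sum_R|b_R|^2|R|\le|U|^{1-2/p}.
\]

\begin{thm}\label{thm:yes}
Suppose that $\Omega$ is polyhedral, $\Psi$ is arbitrary and $0<p<\infty$. There are shards $\mathfrak R$, functions $\Theta_R\in H^p(\D)$ and continuous linear functionals $c_R$ with the following properties.
\begin{enumerate}
\item If $s(b)\in L^p(\N)$, then $\sum b_R\Theta_R$ converges unconditionally in $H^p(\D)$ and has norm at most $C\|s(b)\|_p$.
\item Every $F\in H^p(\D)$ equals $\sum c_R(F)\Theta_R$, and $\|s(c(F))\|_p\approx\|F\|_p$.
\item If $p\le1$, then $F\in H^p(\D)$ if and only if $F=\sum\gamma_ja_j$ with atoms $a_j$ and $\sum|\gamma_j|^p<\infty$. The infimum of $\sum|\gamma_j|^p$ is comparable to $\|F\|_p^p$.
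\end{enumerate}
\end{thm}

The proof of Theorem \ref{thm:yes} adapts the methods of Frazier--Jawerth \cite{FJ} and Chang--Fefferman \cite{CF}. It does not require $\Psi$ to be diagonal, nor $\N$ to be a quotient of a product of Heisenberg groups.

The idea behind Theorem \ref{thm:no} is the following. In a lattice, two elements have a median that is smaller than both. Grothendieck's inequality shows that a complemented subspace inherits a vector-valued form of this operation. Curvature lets us place copies of one holomorphic function on an arbitrary finite family of strips, and Besicovitch configurations turn the overlap of these strips into arbitrary convex weights. After averaging over the group of shears, we obtain a holomorphic median that is bounded for all convex weights at once. This contradicts a uniqueness theorem.

The localization at boundary points is modelled on Y.~Meyer's lemma in \cite{Fe}. The use of several incompatible norms on the blocks of an unconditional decomposition goes back to Johnson--Lindenstrauss--Schechtman \cite{JLS} and Komorowski--Tomczak-Jaegermann \cite{KT}. Group averaging was used for translation invariant spaces by Kwapie\'n--Pe\l czy\'nski \cite{KP}.

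\begin{rem}
We do not decide the case of cones that are neither polyhedral nor have a curved dual, such as cones with countably many faces. Theorem \ref{thm:no} uses convexity and is not claimed for $p<1$.
\end{rem}

The paper is organized as follows. Section 2 introduces the tubes of a polyhedral Siegel domain and their maximal function, and Section 3 proves Theorem \ref{thm:yes}. Section 4 contains two lemmas, on medians and on Besicovitch weights. In Section 5 we transfer the median from $H^p(\D)$ to a model space. Section 6 shows that the model space has no median and completes the remaining proofs. Standard facts about $H^p(\D)$ are recalled in the appendix.

\section{Tubes and the tube maximal function}

In this section and the next, $\overline\Omega$ is generated by nonzero vectors $v_1,\dots,v_d$. No constant depends on the scale $k$ introduced below.

\subsection{Tubes}
Fix $\varphi\in C_c^\infty(\frac12,2)$ with $\sum_j\varphi(2^{-j}y)=1$ for $y>0$, and $\tilde\varphi\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. For $k\in\mathbb Z^d$ let
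\[
\Phi_k(\lambda):=\prod_{i=1}^d\varphi(2^{-k_i}\lambda\cdot v_i),\qquad
\tilde\Phi_k(\lambda):=\prod_{i=1}^d\tilde\varphi(2^{-k_i}\lambda\cdot v_i).
\]
Then $\sum_k\Phi_k=\one_{\Omega^*}$. We keep only those $k$ for which $\Phi_k\not\equiv0$, and choose $\lambda_k\in\operatorname{supp}\Phi_k$. Define
\[
|z|_k:=A_{\lambda_k}[z]^{1/2},\qquad |t|_k:=\min\Big\{\sum2^{k_i}|s_i|;\ t=\sum s_iv_i\Big\},
\]
and $\|(z,t)\|_k:=\max(|z|_k,|t|_k^{1/2})$. A {\it tube} is a set
\[
T_k(g,\rho):=\{gh;\ \|h\|_k\le\rho\}.
\]
Its measure is $\rho^Q|T_k|$, where $Q=2n+2m$ and $T_k=T_k(0,1)$. The {\it localized Cauchy--Szeg\H o kernel} is
\[
S_k(z,t):=\frac{(2/\pi)^n}{(2\pi)^m}\int\tilde\Phi_k(\lambda)\det A_\lambda\,e^{-A_\lambda[z]+i\lambda\cdot t}\,d\lambda .
\]

\begin{lem}\label{lem:kernel}
We have $\|gh\|_k\le C(\|g\|_k+\|h\|_k)$. For every $N$ and for $\|h\|_k\le1$,
\[
|S_k(g)|\le\frac{C_N}{|T_k|(1+\|g\|_k)^N},\qquad
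|S_k(gh)-S_k(g)|\le\frac{C_N\|h\|_k}{|T_k|(1+\|g\|_k)^N}.
\]
\end{lem}

\begin{proof}
Write $\Psi(z)=\sum s_iv_i$ with $s_i\ge0$. For $\lambda\in\operatorname{supp}\tilde\Phi_k$ we get $A_\lambda[z]\approx\sum2^{k_i}s_i$. Hence $A_\lambda\approx A_{\lambda_k}$ and $|\Psi(z)|_k\le C|z|_k^2$. By polarization, $|\operatorname{Im}\Psi(z,z')|_k\le C|z|_k|z'|_k$, which gives the first assertion.

Choose linear coordinates in which $|z|_k=|z|$ and $|t|_k\approx|t|$. In these coordinates the coefficients of $\Psi$ are bounded. The norm dual to $|\cdot|_k$ is $\max_i2^{-k_i}|\lambda\cdot v_i|$, so $\tilde\Phi_k$ has bounded support and bounded derivatives. Thus $\tilde\Phi_k(\lambda)\det A_\lambda\,e^{-A_\lambda[z]}$ lies in a bounded subset of the Schwartz class in $(z,\lambda)$. The estimates follow, because the measure $S_k\,dg$ does not depend on the coordinates.
\end{proof}

\subsection{The tube maximal function}
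Let $\mathcal Mf(g)$ be the supremum over $k$ and $\rho$ of the averages of $|f|$ on $T_k(g,\rho)$.

\begin{prop}\label{prop:max}
$\mathcal M$ is bounded on $L^q(\N;\ell^r)$ for $1<q,r<\infty$.
\end{prop}

\begin{proof}
The cone $\overline{\Omega^*}$ has finitely many generators $\lambda$, and for each of them $A_\lambda\ge0$. So there is a fixed finite list of complex linear forms $\ell_\beta$ such that
\[
|z|_k^2=\sum_\beta|c_\beta\ell_\beta(z)|^2,
\]
with $c_\beta\ge0$ depending on $k$. Choose $n$ of the forms $c_\beta\ell_\beta$ whose determinant has maximal modulus. By Cramer's rule, the others are combinations of these with coefficients of modulus at most $1$. So $\{|z|_k\le1\}$ is comparable to a polydisc in one of finitely many bases. In the same way, $\{|t|_k\le1\}$ is comparable to a parallelotope spanned by $m$ of the vectors $2^{-k_i}v_i$.

We obtain a real basis $X_1,\dots,X_{2n+m}$ of the Lie algebra, taken from a finite list. The bijection $x\mapsto\prod_a\exp(x_aX_a)$ has constant Jacobian. By the bound on $\operatorname{Im}\Psi$ above, $T_k(0,\rho)$ is contained in the image of a centred box of comparable measure. Hence $\mathcal M$ is dominated by a finite sum of compositions of maximal operators along one-parameter subgroups. Each of these satisfies the Fefferman--Stein inequality \cite{FS}.
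\end{proof}

\section{Atomic decomposition over polyhedral cones}

\subsection{Littlewood--Paley functions}
Let $\Delta_k$ be the Fourier multiplier $\Phi_k$ in the variable $t$. By \eqref{eq:H2}, every $F\in H^2(\D)$ satisfies the reproducing formula
\begin{equation}\label{eq:repr}
F=\sum_k\Delta_kF,\qquad \Delta_kF=\Delta_kF*S_k .
\end{equation}
For $f\in L^2(\N)$, the function $f*S_k$ belongs to $H^2(\D)$ and its $t$-spectrum lies in $\operatorname{supp}\tilde\Phi_k$.

\begin{lem}\label{lem:LP}
Let $0<p<\infty$. For $F\in H^2\cap H^p$, and for finitely many $G_k\in L^2(\N)$ with $t$-spectrum in $\operatorname{supp}\tilde\Phi_k$,
\[
\sq{\sum_k|\Delta_kF|^2}_p\le C\|F\|_p,\qquad
\Big\|\sum_kG_k\Big\|_p\le C\sq{\sum_k|G_k|^2}_p .
\]
\end{lem}

\begin{proof}
On the real line, for functions with spectrum in $[0,\infty)$, these are the two halves of the Littlewood--Paley characterization of $H^p(\C_+)$; see \cite[Chapters 2 and 5]{Tr}. They extend to $\ell^2$-valued functions by the Khintchine--Kahane inequality. Apply them successively on almost every line parallel to $v_1,\dots,v_d$.
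\end{proof}

Fix $r=\frac12\min(p,1)$ and $N>Q/r$. For $F\in H^2(\D)$ put
\[
F_k^*(g):=\sup_h|\Delta_kF(gh)|(1+\|h\|_k)^{-N}.
\]
This is finite by \eqref{eq:repr}, and $F_k^*(gh)\le C(1+\|h\|_k)^NF_k^*(g)$.

\begin{lem}\label{lem:Peetre}
For $F\in H^2\cap H^p$ we have $\|(\sum_k|F_k^*|^2)^{1/2}\|_p\le C\|F\|_p$. Moreover $|\Delta_kF(gh)-\Delta_kF(g)|\le C\|h\|_kF_k^*(g)$ for $\|h\|_k\le1$.
\end{lem}

\begin{proof}
The second assertion follows from \eqref{eq:repr} and Lemma \ref{lem:kernel}. The same two facts give
\begin{align*}
F_k^*(g)&\le\frac C{|T_k|}\int\frac{|\Delta_kF(gh)|}{(1+\|h\|_k)^N}\,dh\\
&\le F_k^*(g)^{1-r}\frac C{|T_k|}\int\frac{|\Delta_kF(gh)|^r}{(1+\|h\|_k)^{Nr}}\,dh .
\end{align*}
Thus $F_k^*\le C\mathcal M(|\Delta_kF|^r)^{1/r}$. Now use Proposition \ref{prop:max} and Lemma \ref{lem:LP}.
\end{proof}

\subsection{Shards and atoms}
Let $0<\eta<1$. For each $k$, a maximal $\eta$-separated set for $\|\cdot\|_k$ yields points $g_R$ and a measurable partition $\mathfrak R_k$ of $\N$ with
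\[
T_k(g_R,c\eta)\subset R\subset T_k(g_R,\eta),\qquad R\in\mathfrak R_k .
\]
Let $\mathfrak R$ be the disjoint union of the $\mathfrak R_k$, and put $\Theta_R:=\one_R*S_k$ for $R\in\mathfrak R_k$. These functions lie in $H^2$ and decay rapidly on $\N$, so they lie in $H^p$.

\begin{proof}[Proof of Theorem \ref{thm:yes}]
(1) Let $b$ be finitely supported and set $f_k=\sum_{R\in\mathfrak R_k}b_R\one_R$. By Lemma \ref{lem:kernel} and since $r\le1$,
\[
|f_k*S_k(g)|^r\le C\sum_{R\in\mathfrak R_k}\frac{|b_R|^r}{(1+\|g^{-1}g_R\|_k)^{Nr}}\le C_\eta\,\mathcal M(|f_k|^r)(g).
\]
Lemma \ref{lem:LP} and Proposition \ref{prop:max} give $\|\sum b_R\Theta_R\|_p\le C_\eta\|s(b)\|_p$. The general case, with unconditional convergence, follows by dominated convergence.

(2) For $F\in H^2\cap H^p$ take $b_R=\Delta_kF(g_R)$, and define $f_k$ as above. On $R$ we have $|b_R|\le CF_k^*$, so $\|s(b)\|_p\le C\|F\|_p$. Hence the map $F\mapsto b$ and the operator $TF:=\sum b_R\Theta_R$ extend continuously to $H^p$.

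By Lemma \ref{lem:Peetre}, the function $e_k=\Delta_kF-f_k$ satisfies $|e_k|\le C\eta F_k^*$. Therefore $|e_k*S_k|\le C\eta F_k^*$. By \eqref{eq:repr}, and by the preceding estimates with $p=2$, we have $F-TF=\sum_ke_k*S_k$ in $L^2$. Lemmas \ref{lem:LP} and \ref{lem:Peetre} and Fatou's lemma now give
\[
\|F-TF\|_p\le C\eta\|F\|_p,
\]
with $C$ independent of $\eta$. Fix $\eta$ so small that $T$ is invertible. Then $c_R(F):=b_R(T^{-1}F)$ has the required properties.

(3) By H\"older's inequality and (1), atoms are uniformly bounded in $H^p$. Conversely, let $b=c(F)$ and $U_j=\{s(b)>2^j\}$. Each $R$ with $b_R\ne0$ belongs to exactly one family
\[
\mathfrak Q_j:=\{R;\ |R\cap U_j|>|R|/2\ge|R\cap U_{j+1}|\}.
\]
For a suitable $c>0$, the shards of $\mathfrak Q_j$ lie in the open set $\tilde U_j=\{\mathcal M\one_{U_j}>c\}$, and $|\tilde U_j|\le C|U_j|$. Moreover,
\[
\sum_{R\in\mathfrak Q_j}|b_R|^2|R|\le2\int_{\tilde U_j\setminus U_{j+1}}s(b)^2\le2^{2j+3}|\tilde U_j| .
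\]
So $\sum_{R\in\mathfrak Q_j}b_R\Theta_R$ is an atom multiplied by $\gamma_j=2^{j+2}|\tilde U_j|^{1/p}$. Finally $\sum\gamma_j^p\le C\|s(b)\|_p^p\le C\|F\|_p^p$.
\end{proof}

\section{Medians and Besicovitch weights}

From now on $1\le p<\infty$.

\subsection{Medians}
Square functions in a Banach lattice are defined by Krivine's functional calculus and are monotone in the moduli of their entries. We use two standard inequalities. In every Banach lattice,
\begin{equation}\label{eq:Kh}
\sq{\sum|y_i|^2}\le\sqrt2\ \mathbb E\Big\|\sum\pm y_i\Big\|,
\end{equation}
by Khintchine's inequality \cite[Section 1.d]{LT}. For every bounded linear operator $P$ between Banach lattices,
\begin{equation}\label{eq:Gr}
\sq{\sum|Py_i|^2}\le K_G\|P\|\,\sq{\sum|y_i|^2},
\end{equation}
by the Grothendieck--Krivine theorem \cite[Theorem 1.f.14]{LT}.

\begin{lem}\label{lem:median}
Let $H$ be a closed subspace of a complex $L^p$ space which, as a real space, is isomorphic to a complemented subspace of a Banach lattice. Then there are a map $\mathfrak m:H\times H\to H$ and a constant $C$ such that, for all finite families $F_i,F_i'\in H$ and $G_i=\mathfrak m(F_i,F_i')$,
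\begin{align*}
\sq{\sum|G_i|^2}_p&\le C\min\Big\{\sq{\sum|F_i|^2}_p,\ \sq{\sum|F_i'|^2}_p\Big\},\\
\sq{\sum|G_i-F_i|^2}_p&\le C\sq{\sum|F_i-F'_i|^2}_p .
\end{align*}
\end{lem}

\begin{proof}
Let $J:H\to\mathcal E$ and $P:\mathcal E\to H$ be bounded real linear maps with $PJ=I$, where $\mathcal E$ is a Banach lattice. The median
\[
\operatorname{med}(y,y'):=(y\wedge y')\vee(y\wedge0)\vee(y'\wedge0)
\]
of $0,y,y'$ satisfies
\[
|\operatorname{med}(y,y')|\le|y|\wedge|y'|,\qquad|\operatorname{med}(y,y')-y|\le|y-y'| .
\]
Put $\mathfrak m(F,F'):=P\operatorname{med}(JF,JF')$. By \eqref{eq:Kh} and Khintchine's inequality in $L^p$, the map $J$ is bounded for square function norms. So is $P$, by \eqref{eq:Gr} applied to $\operatorname{Re}P$ and $\operatorname{Im}P$. Since $G_i-F_i=P(\operatorname{med}(JF_i,JF_i')-JF_i)$, both estimates follow.
\end{proof}

\subsection{Besicovitch weights}
A {\it Besicovitch weight} is a function on $\R$ of the form
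\[
w(x)=\int_\R\Big(\sum_j\one_{[0,1)}(y-a_j-s_jx)\Big)^{p/2}dy,
\]
for finitely many distinct pairs $(a_j,s_j)\in\R^2$. These weights are bounded and include the constant $1$. The class is invariant under invertible affine changes of $x$.

\begin{lem}\label{lem:Bes}
Let $p\ne2$, and let $\mu_1,\mu_2$ be finite positive measures on $\R$. If $\int w\,d\mu_1\le\int w\,d\mu_2$ for every Besicovitch weight $w$, then $\int\omega\,d\mu_1\le\int\omega\,d\mu_2$ for every convex function $\omega\ge0$.
\end{lem}

\begin{proof}
Such an $\omega$ is a nonnegative constant plus a positive superposition of functions $(\pm x-b)_+$. So it is enough to treat $\omega=x_+$, and we may assume $\int x_+\,d\mu_2<\infty$.

We use an explicit Perron tree (cf. \cite{Ke}). Let $0<\theta\le\frac12$ and $\Lambda\geq3$. Put $x_k=1+(N-k)\theta$ for $1\le k\le N$, where $N$ is so large that $x_1\ge\Lambda$. Consider the $2^N$ strips of vertical width $1$ along the lines
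\[
y=\sum_{k=1}^N\epsilon_k2^{N-k}(x_k-x),\qquad\epsilon\in\{0,1\}^N .
\]
If $x\le0$, the numbers $x_k-x$ decrease and are at least $1$. Two lines whose digits first differ at $k$ are then at vertical distance at least $x_k-x\ge1$. So the strips are disjoint over $x\le0$.

If $2\le x\le\Lambda$, choose $k$ with $x_k\ge x>x_{k+1}$. Then $N-k\ge1/\theta$. The lines with given $\epsilon_1,\dots,\epsilon_k$ lie in an interval of length at most
\[
\sum_{i>k}2^{N-i}(i-k)\theta\le2\theta\,2^{N-k}.
\]
So the union of the strips has a section of measure at most $2^N(2\theta+2^{-1/\theta})\le3\theta\,2^N$. Let $w$ be the corresponding weight divided by $2^N$. Then $w=1$ on $(-\infty,0]$, and H\"older's inequality gives
\[
\begin{cases}
w\le(3\theta)^{1-p/2}\ \text{ on }[2,\Lambda],\quad w\le1\ \text{ on }\R,&\text{if }p<2,\\
w\ge(3\theta)^{1-p/2}\ \text{ on }[2,\Lambda],&\text{if }p>2.
\end{cases}
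\]

{\it Case i: $p<2$.} Take $\Lambda=\theta^{-2}$. As $\theta\to0$, the functions $w(-x/\theta)$ converge boundedly to $\one_{[0,\infty)}$. So the inequality holds for this function and its translates. Integrating over translations gives it for $x_+$.

{\it Case ii: $p>2$.} Take $\Lambda=3$ and $w_1(x)=w(x-1)$. Then $w_1=1$ on $(-\infty,1]$, and $\kappa:=\int_1^\infty w_1(u)u^{-2}du\to\infty$ as $\theta\to0$. The inequality holds for
\[
W(x):=\frac1\kappa\int_0^{\sqrt\kappa}w_1(x/t)\,dt .
\]
Substituting $u=x/t$ for $x>0$, we find
\[
W(x)=x_++\frac{\sqrt\kappa-x_+}{\kappa}\quad\text{for }x\le\sqrt\kappa,\qquad W(x)\le x\quad\text{for }x>\sqrt\kappa .
\]
So $W\to x_+$ and $W\le x_++1$. Apply Fatou's lemma for $\mu_1$ and dominated convergence for $\mu_2$.
\end{proof}

\section{Transference to a model space}

\subsection{The two models}
Suppose that $\Omega^*$ is curved. On the open part of the $C^2$ hypersurface where the second fundamental form is nonzero, choose a point at which the rank of $A_\lambda$ is maximal. The rank is constant nearby. So there is a $C^1$ curve $\lambda(\sigma)$ in this hypersurface along which the rank is constant, and whose unit inner normal $v(\sigma)$ satisfies $v'(0)\ne0$. We define real vector spaces $X,Y$, a linear map $L:X\to Y$, a measure $\nu$ on $X$, and spaces $\HH_0\subset\HH\subset L^p(\nu)$ as follows.

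{\it Model I: $A_{\lambda(0)}$ is positive definite, or $n=0$.} Let $X=Y=\R$, let $L$ be the identity, and let $\nu$ be Lebesgue measure. Let $\HH=H^p(\C_+)$. Let $\HH_0$ be its dense subspace of Schwartz functions with compact spectrum in $(0,\infty)$.

{\it Model II: $A_{\lambda(0)}$ is singular.} Fix $\mu\in\Omega^*$ and choose the coordinates in $\C^n$ so that $A_\mu=I$. Let $X=\ker A_{\lambda(0)}$ and $Y=X^\perp$. For small $\sigma$,
\[
\ker A_{\lambda(\sigma)}=\{x+L_\sigma x;\ x\in X\},\qquad L_\sigma=\sigma L+o(\sigma),
\]
with complex linear maps $L_\sigma,L:X\to Y$. If $x\ne0$, then $\Psi(x+L_\sigma x)$ is a nonzero vector of $\overline\Omega$ orthogonal to $\lambda(\sigma)$. The supporting hyperplane of $\Omega^*$ at $\lambda(\sigma)$ is unique, so this vector is a positive multiple of $v(\sigma)$. Since $v'(0)\neq0$, it follows that $L\ne0$.

Choose a unit vector $e\in Y$ and unitary coordinates on $X$ such that $\langle Lx,e\rangle$ is a positive multiple of $x_1$. On $Y$ use a real orthonormal basis containing $e$ and $ie$. Let $d\nu=e^{-p|x|^2}dx$, and let $\HH=\HH_0$ be the Fock space of entire functions in $L^p(\nu)$.

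In both models, closed balls of $\HH$ are compact in the topology of distributions. For Model I with $p=1$ this is the theorem of F. and M. Riesz.

Let $\square$ be the half-open unit cube of $Y$. For $\alpha=(a,s)$ in the abelian group $\mathbb G:=Y\times\R$, define the strip
\[
E_\alpha:=\{(x,y)\in X\times Y;\ y-a-sLx\in\square\}.
\]
For a nonempty finite set $S\subset\mathbb G$ and functions $\psi_\alpha$ on $X$, put
\[
\|(\psi_\alpha)\|_S^p:=\int_X\int_Y\Big(\sum_{\alpha\in S}|\psi_\alpha(x)|^2\one_{E_\alpha}(x,y)\Big)^{p/2}dy\,d\nu(x).
\]
We write $\|\phi\|_S$ when all $\psi_\alpha$ equal $\phi$. Note that $\|\phi\|_\HH\le\|\phi\|_S\le\#S\,\|\phi\|_\HH$. The shear $(x,y)\mapsto(x,y+a'+s'Lx)$ maps $E_\alpha$ to $E_{\alpha+\beta}$, where $\beta=(a',s')$. Hence
\begin{equation}\label{eq:shear}
\|(\psi_\alpha)\|_{S+\beta}=\|(\psi_{\alpha+\beta})\|_S,\qquad \|\phi\|_{S+\beta}=\|\phi\|_S .
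\end{equation}
A rapidly decreasing function $\chi$ on $Y$ is dominated by a summable combination of indicators of translates of $\square$. So Minkowski's inequality gives
\begin{equation}\label{eq:tails}
\sq{\sum_{\alpha\in S}|\phi(x)\chi(y-a-sLx)|^2}_{L^p(d\nu\,dy)}\le C_\chi\|\phi\|_S .
\end{equation}

\subsection{A transference lemma}

\begin{lem}\label{lem:transfer}
There is a constant $C$ with the following property. Let $\mathcal A\subset\mathbb G$ be finite, let $\rho>1$, and let $\mathcal F\subset\HH_0$ be a finite dimensional subspace. Then for $\alpha\in\mathcal A$ there are linear maps $U_\alpha:\mathcal F\to H^p(\D)$, and linear maps $V_\alpha$ from $H^p(\D)$ to functions on $X$, such that for all nonempty $S\subset\mathcal A$, $\phi\in\mathcal F$ and $F_\alpha\in H^p(\D)$,
\begin{enumerate}
\item[(a)] $\|(\sum_{\alpha\in S}|U_\alpha\phi|^2)^{1/2}\|_p\le C\|\phi\|_S$;
\item[(b)] $\|(\one_{|x|\le\rho}V_\alpha F_\alpha)\|_S\le C\|(\sum_{\alpha\in S}|F_\alpha|^2)^{1/2}\|_p$;
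\item[(c)] $\|V_\alpha U_\alpha\phi-\phi\|_\HH\le\rho^{-1}\|\phi\|_\HH$.
\end{enumerate}
In Model I, $V_\alpha$ maps $H^p(\D)$ into $\HH$ with norm at most $C$. In Model II, $V_\alpha F$ is entire.
\end{lem}

\begin{proof}
It suffices to prove (a) with an additional factor $\kappa$, and the bounds for $V_\alpha$ with the factor $\kappa^{-1}$, for some $\kappa>0$. Indeed, we can then renormalize the maps. Since $\|\phi\|_S\ge\|\phi\|_\HH$, errors $o(1)\|\phi\|_\HH$ in (a) are harmless.

{\it Model I.} Choose linear coordinates $t=(x,y,u)\in\R\times\R\times\R^{m-2}$ with $v(0)=(1,0,0)$ and $v'(0)=(0,1,0)$. Dilate the coordinate $y$ by a large factor. For each slope $s$ occurring in $\mathcal A$, we then find a point $\lambda_s$ of the curve, near $\lambda(0)$, with inner normal
\[
v_s=(1,s,r_s).
\]
Here $|r_s|\le1/\rho$ is as small as we wish, and $A_{\lambda_s}\approx I$ uniformly. The Jacobian of these coordinates is absorbed in $\kappa$.

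Write $t=(x,t')$ and $\gamma_\alpha(x)=(a+sx,r_sx)$. Fix a Schwartz function $\chi$ on $\R^{m-1}$ with compact spectrum and $\int_{[0,1)^{m-1}}\chi=1$. For small $\tau>0$ put
\[
f_\alpha(t):=\phi(x)\chi(t'-\gamma_\alpha(x)),\qquad U_\alpha\phi(z,w):=e^{i\lambda_s\cdot w}f_\alpha(\tau w).
\]
The spectrum of $f_\alpha$ is a compact subset of $\{\xi\cdot v_s>0\}$. So for small $\tau$ the spectrum of $U_\alpha\phi$ in $w$ is a compact subset of $\Omega^*$, and $U_\alpha\phi\in H^p(\D)$. Its boundary value at $(z,t/\tau)$ is
\[
e^{i\lambda_s\cdot t/\tau}\,e^{-A_{\lambda_s}[z]}f_\alpha(t+i\tau\Psi(z)).
\]
We have $|f_\alpha(t+iy)|\le C_N(1+|t|)^{-N}e^{C|y|}$. So, apart from the unimodular factor, this converges in $L^p(dz\,dt)$ to $e^{-A_{\lambda_s}[z]}f_\alpha(t)$ as $\tau\to0$. As $r_s\to0$, the function $f_\alpha$ converges in $L^p$ to $\phi(x)\chi(y-a-sx,u)$. Choosing first $r_s$ and then $\tau$ small, we get (a) from \eqref{eq:tails}, with $\kappa=\tau^{-m/p}$.

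For a boundary function $F(z,t)$ let $F_s(z,t):=e^{A_{\lambda_s}[z]-i\lambda_s\cdot t/\tau}F(z,t/\tau)$, and define
\[
V_\alpha F(x):=\frac1{|\{|z|\le1\}|}\int_{|z|\le1}\int_{[0,1)^{m-1}}F_s\big(z,(x,\gamma_\alpha(x)+t')\big)\,dt'\,dz .
\]
The average in $z$ is omitted if $n=0$. By convexity, the spectrum of $F_s(z,\cdot)$ lies in $\{\xi\cdot v_s\ge0\}$. So its restriction to almost every line parallel to $v_s$ belongs to $H^p(\C_+)$. Hence $V_\alpha F\in\HH$, and $\|V_\alpha F\|_\HH\le C\tau^{m/p}\|F\|_p$. The convergence above gives (c) for small $\tau$. Finally, for $|x|\le\rho$,
\[
|V_\alpha F(x)|\one_{E_\alpha}(x,y)\le C\int_{|z|\le1}\int_{|t'-(y,0)|\le C}|F(z,(x,t')/\tau)|\,dt'\,dz .
\]
The operator on the right does not depend on $\alpha$. So (b) follows from the inequalities of Minkowski and H\"older.

{\it Model II.} Fix a nonzero Schwartz function $h$ on $\R^m$ with compact spectrum in $\Omega^*$. Put $\tilde h(w)=\overline{h(\bar w)}/\|h\|_2^2$, so that $\int h\tilde h=1$. For small $\tau>0$ and $\alpha=(a,s)$, let
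\[
\lambda:=\tau^{-2}\lambda(\tau s),\qquad b:=\tau a,\qquad e_\alpha(z):=\exp\big(2\langle A_\lambda z,b\rangle-A_\lambda[b]\big).
\]
The function $e_\alpha$ is entire, and $|e_\alpha(z)|e^{-A_\lambda[z]}=e^{-A_\lambda[z-b]}$. Write $z=x+\tau y$ with $x\in X$ and $y\in Y$. Then
\begin{equation}\label{eq:transversal}
A_\lambda[z-b]=A_{\lambda(\tau s)}[y-y_\alpha(x)]\approx|y-y_\alpha(x)|^2,
\end{equation}
where $y_\alpha(x):=a+\tau^{-1}L_{\tau s}x$. Note that $y_\alpha(x)\to a+sLx$ as $\tau\to0$. Define
\[
U_\alpha\phi(z,w):=\phi(x)\,e_\alpha(z)\,e^{i(\lambda+\mu)\cdot w}h(\tau w).
\]
On the boundary, its modulus is at most
\[
|\phi(x)|e^{-|x|^2}\,e^{-c|y-y_\alpha(x)|^2}\,|h(\tau t+i\tau\Psi(z))| .
\]
The last factor does not depend on $\alpha$, and its norm in $L^p(dt)$ is at most $\tau^{-m/p}\|h\|_p$. The same bounds hold after translating $w$ by an element of $i\Omega$, so $U_\alpha\phi\in H^p(\D)$. Dominated convergence in $x$ and \eqref{eq:tails} give (a) for small $\tau$, with $\kappa=\tau^{(\dim_\R Y-m)/p}$.

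For $F\in H^p(\D)$ let
\[
F_\alpha^\flat(z):=\frac{\tau^m}{e_\alpha(z)}\int_{\operatorname{Im}w=y_0}F(z,w)\,e^{-i(\lambda+\mu)\cdot w}\,\tilde h(\tau w)\,dw,\qquad y_0\in\Psi(z)+\Omega .
\]
By Cauchy's theorem the integral does not depend on $y_0$. Locally in $z$ a single $y_0$ can be used, so $F_\alpha^\flat$ is entire. Put
\[
V_\alpha F(x):=F_\alpha^\flat(x+\tau y_\alpha(x)).
\]
This is entire, and $V_\alpha U_\alpha\phi=\phi$. Let $y_0\to\Psi(z)$. For almost every $z$ with $\tau|z|^2\le1$ we obtain, in terms of the boundary function,
\[
|F_\alpha^\flat(z)|\le Ce^{|z|^2+A_\lambda[z-b]}\,\tau^m\int|F(z,t)|(1+\tau|t|)^{-m-1}dt .
\]
Now let $|x|\le\rho$ and let $\tau$ be small. Apply the mean value property to $y'\mapsto F_\alpha^\flat(x+\tau y')$ on the ball $|y'-y_\alpha(x)|\le1$. There $A_\lambda[z-b]\le C$ by \eqref{eq:transversal}, and $|z|^2\le|x|^2+1$. Consequently, for almost every such $x$,
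\[
|V_\alpha F(x)|e^{-|x|^2}\one_{E_\alpha}(x,y)\le C\tau^m\int_{|y'-y|\le C}\int\frac{|F(x+\tau y',t)|}{(1+\tau|t|)^{m+1}}\,dt\,dy' .
\]
Again the operator on the right does not depend on $\alpha$. Minkowski's and H\"older's inequalities give (b) with the factor $\kappa^{-1}$.
\end{proof}

\subsection{Averaging over shears}
Let $\ell(x)=x$ in Model I. In Model II, let $\ell(x)$ denote either of the forms $\operatorname{Re}x_1$ and $\operatorname{Im}x_1$. For a function $\omega\ge0$ on $\R$ put
\[
N_{\omega\circ\ell}(\phi):=\Big(\int_X|\phi(x)|^p\,\omega(\ell(x))\,d\nu(x)\Big)^{1/p}.
\]

\begin{prop}\label{prop:median}
Let $p\neq2$ and let $\Omega^*$ be curved. Suppose that $H^p(\D)$ is isomorphic to a complemented subspace of a Banach lattice. Then there is a constant $C$ such that for all $\phi,\phi'\in\HH$ there is $\psi\in\HH$ satisfying
\begin{align}
\|\psi-\phi\|_\HH&\le C\|\phi-\phi'\|_\HH,\label{eq:m1}\\
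N_{\omega\circ\ell}(\psi)&\le C\min\{N_{\omega\circ\ell}(\phi),N_{\omega\circ\ell}(\phi')\},\label{eq:m2}
\end{align}
for every convex $\omega\ge0$ and each choice of $\ell$.
\end{prop}

\begin{proof}
First let $\phi,\phi'\in\HH_0$. For each pair $(\mathcal A,\rho)$ take the maps of Lemma \ref{lem:transfer}, with $\mathcal F$ spanned by $\phi$ and $\phi'$. Set
\[
\psi_\alpha^{\mathcal A,\rho}:=V_\alpha\,\mathfrak m(U_\alpha\phi,U_\alpha\phi').
\]
By (a), (b) and Lemma \ref{lem:median}, for $S\subset\mathcal A$,
\begin{align*}
\|(\one_{|x|\le\rho}\psi_\alpha^{\mathcal A,\rho})\|_S&\le C\min\{\|\phi\|_S,\|\phi'\|_S\},\\
\|(\one_{|x|\le\rho}(\psi_\alpha^{\mathcal A,\rho}-V_\alpha U_\alpha\phi))\|_S&\le C\|\phi-\phi'\|_S .
\end{align*}
Pass to the limit along an ultrafilter as $\mathcal A\uparrow\mathbb G$ and $\rho\to\infty$. In Model I the functions $\psi_\alpha^{\mathcal A,\rho}$ are bounded in $\HH$. In Model II they are entire, and eventually bounded in $L^p(\nu)$ on each ball, with a bound independent of the ball. So for each $\alpha$ they converge as distributions to some $\psi_\alpha\in\HH$. The norms $\|\cdot\|_S$ are lower semicontinuous for this convergence. Using (c), we get for every finite $S\subset\mathbb G$
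\begin{equation}\label{eq:family}
\|(\psi_\alpha)\|_S\le C\min\{\|\phi\|_S,\|\phi'\|_S\},\qquad\|(\psi_\alpha-\phi)\|_S\le C\|\phi-\phi'\|_S .
\end{equation}
By density and one more limit, a family satisfying \eqref{eq:family} exists for all $\phi,\phi'\in\HH$.

The set of all such families is a nonempty convex subset of $\HH^{\mathbb G}$. It is compact in the product of the distribution topologies, since singletons $S$ confine each $\psi_\alpha$ to a ball. By \eqref{eq:shear} it is invariant under translations of the index. These translations commute, so the Markov--Kakutani theorem gives a fixed point. This is a constant family $\psi_\alpha=\psi$. Taking a singleton $S$ proves \eqref{eq:m1}.

In Model I, $\|\psi\|_S=N_{w\circ\ell}(\psi)$, where $w$ is the Besicovitch weight defined by $S$. In Model II, take a Besicovitch weight $w$ defined by pairs $(a_j,s_j)$. Let $S_M$ consist of the pairs $(a,s_j)$ for which the coordinate of $a$ along $e$ (respectively $ie$) is $a_j$, and the other $\dim_\R Y-1$ coordinates range over $\{1,\dots,M\}$. In those other directions, the cubes with a given $j$ tile a box of side $M$. For fixed $x$ the relative shifts of these boxes are bounded. Therefore
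\[
M^{1-\dim_\R Y}\int_Y\Big(\sum_{\alpha\in S_M}\one_{E_\alpha}(x,y)\Big)^{p/2}dy\longrightarrow w(c\,\ell(x))
\]
pointwise and boundedly as $M\to\infty$, where $c>0$ is fixed.

So in both models \eqref{eq:m2} holds with any Besicovitch weight in place of $\omega$. Apply Lemma \ref{lem:Bes} to the images under $\ell$ of $|\psi|^p\nu$ and $C^p|\phi|^p\nu$, and likewise with $\phi'$.
\end{proof}

\section{Non-existence of atomic decompositions}

\begin{proof}[Proof of Theorem \ref{thm:no}]
We show that the conclusion of Proposition \ref{prop:median} is false in both models.

{\it Model I.} Let $q(x)=x-\sqrt{x^2-1}$, with the branch for which $|q|<1$ on $\C_+$. Then $0<q<1$ on $(1,\infty)$, and $-1<q<0$ on $(-\infty,-1)$. The functions $g_k=\exp(-e^{kq})$ belong to $H^\infty(\C_+)$. On these two half lines they take values in $(0,1)$. As $k\to\infty$, they tend to $0$ on the first and to $1$ on the second. Put
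\[
\phi_0(x)=(x+i)^{-3},\qquad\phi_k=g_k\phi_0,\qquad\phi_k'=(g_k-1)\phi_0,
\]
and let $\psi_k$ be given by Proposition \ref{prop:median} for the pair $\phi_k,\phi_k'$. Since $\phi_k-\phi_k'=\phi_0$, the functions $\phi_k-\psi_k$ are bounded in $\HH$ by \eqref{eq:m1}.

By dominated convergence, $N_{(x-1)_+}(\phi_k)\to0$ and $N_{(-1-x)_+}(\phi_k')\to0$. So \eqref{eq:m2} shows that $\psi_k\to0$ in $L^p_{\rm loc}(\{|x|>1\})$. A subsequence of $\phi_k-\psi_k$ therefore converges, as distributions, to an element of $H^p(\C_+)$ that vanishes on $(1,\infty)$ and equals $\phi_0$ on $(-\infty,-1)$. This is impossible, because a nonzero function in $H^p(\C_+)$ cannot vanish on an interval.

{\it Model II.} Write $\zeta=x_1$, and let $P_k$ be the $k$-th Taylor polynomial of the exponential function. Put
\[
\phi_k=e^{-\zeta^2/3}P_k(\zeta^2/3),\qquad\phi_k'=e^{\zeta^2/3}P_k(-\zeta^2/3).
\]
Both are bounded by $e^{2|\zeta|^2/3}$ and tend to $1$ pointwise. So both tend to $1$ in $\HH$. Take the convex function $\omega(u)=e^{5pu^2/4}$. Since $\frac54<\frac43$,
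\[
N_{\omega\circ\operatorname{Re}\zeta}(\phi_k)<\infty,\qquad N_{\omega\circ\operatorname{Im}\zeta}(\phi_k')<\infty .
\]
By \eqref{eq:m2}, both of these norms are finite for the corresponding $\psi_k$.

Fix the variables other than $\zeta$ outside a null set, and write $\zeta=u+iv$. The sub-mean value inequality on unit discs gives
\[
|\psi_k(\zeta)|\le C_k\exp\big(u^2+v^2-\tfrac54\max(u^2,v^2)+C|\zeta|\big).
\]
In the first quadrant we have $(u-v)^2\le\max(u^2,v^2)$. Hence $|\psi_k(\zeta)e^{i\zeta^2}|\le C_k'e^{-|\zeta|^2/10}$ there. As a function of $\xi=\zeta^2$, the left side is the modulus of a bounded holomorphic function on $\C_+$ that decays exponentially on the real line. Its logarithmic integral diverges, so it vanishes. Thus $\psi_k=0$. Now \eqref{eq:m1} gives $\|\phi_k\|_\HH\le C\|\phi_k-\phi_k'\|_\HH\to0$, which contradicts $\phi_k\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PW}]
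For $n=0$, the treatment of Model I used only two facts. The space consists of all $L^p$ functions with spectrum in $\overline{\Omega^*}$, and $\Omega^*$ is convex and curved. Invariance of $\Omega^*$ under dilations was not used. So the same proof applies to $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:yes} gives $(1)\Rightarrow(2)$.

Assume \eqref{eq:uad}, with all $\Theta_j\ne0$. The completion of the finite sequences in the norm $\sup_{|\theta_j|\le1}\|\sum\theta_jb_j\Theta_j\|_p$ is a Banach lattice. The map $F\mapsto(c_j(F))$ takes values in it by unconditional convergence, and it is bounded by the closed graph theorem. The contraction $b\mapsto\sum b_j\Theta_j$ is a left inverse. This proves $(2)\Rightarrow(3)$.

Finally, $\Omega^*$ is semialgebraic. So a dense open part of $\partial\Omega^*$ is a finite union of connected $C^2$ hypersurfaces \cite[Chapter 9]{BCR}. If (3) holds, they are all flat by Theorem \ref{thm:no}. Then $\partial\Omega^*$ lies in finitely many hyperplanes, so $\Omega^*$ and $\Omega$ are polyhedral.
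\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
Affine homogeneity means that $\Omega$ is a single orbit of the group of those $g\in GL(\Omega)$ for which $g\Psi(z)=\Psi(hz)$ for some $h\in GL_n(\C)$ \cite{PS}. In particular $\Omega$ is semialgebraic \cite{Vi}.

Suppose that $\Omega$ is polyhedral. The identity component of this group fixes every extreme ray, so it is diagonal in a basis of extreme rays. It has an open orbit, so it is the full positive diagonal group, and $\Omega=\R^m_+$. The identity $\det A_{g\lambda}=|\det h|^2\det A_\lambda$ then forces $\det A_\lambda$ to be a monomial. Its degree in $\lambda_j$ is the rank of the $j$-th component of $\Psi$, so these ranks add up to $n$. Hence the components are sums of squares of disjoint groups of coordinates, and $\D$ is a product of Siegel upper half spaces.

This case was excluded, so (3) of Theorem \ref{thm:main} fails for $\D$. But (3) holds for every space with an unconditional basis and for every complemented subspace of an $L^p$ space. By Theorem \ref{thm:main}, it also holds for the Hardy space of a product of Siegel upper half spaces.
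\end{proof}

\appendix
\section{Boundary values and the Cauchy--Szeg\H o kernel}

We recall the facts used above; see \cite{KS} and \cite[Chapter III]{SW}. Let $0<p<\infty$ and $F\in H^p(\D)$. For almost every $z$, the function $F(z,\cdot+i\Psi(z))$ belongs to the Hardy space of the tube over $\Omega$. Its $L^p$ means increase to the norm of its boundary value, and its translates converge to that boundary value in $L^p$. Consequently $F(z,t+i\Psi(z)+iy)$ converges in $L^p(\N)$ as $y\to0$ in $\Omega$, and the limit has norm $\|F\|_p$. For $p\ge1$ the limit has $t$-spectrum in $\overline{\Omega^*}$.

By Smirnov's theorem on half planes, a function in $H^2(\D)$ with boundary value in $L^p(\N)$ belongs to $H^p(\D)$. The space $H^2\cap H^p$ is dense in $H^p$. To see this, fix $y_0\in\Omega$ and a Schwartz function $h$ with compact spectrum in $\Omega^*$ and $h(0)=1$. The translate $F(z,w+i\epsilon y_0)$ is bounded by the sub-mean value property. The functions $F(z,w+i\epsilon y_0)h(\epsilon w)$ therefore lie in $H^2\cap H^p$, and they converge to $F$ as $\epsilon\to0$.

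Convolution on $\N$ is given by $f*K(g)=\int f(h)K(h^{-1}g)\,dh$. The orthogonal projection of $L^2(\N)$ onto $H^2(\D)$ is $f\mapsto f*S$, where, by Gindikin's formula,
\begin{equation}\label{eq:H2}
\int S(z,t)e^{-i\lambda\cdot t}dt=\one_{\Omega^*}(\lambda)\,(2/\pi)^n\det A_\lambda\,e^{-A_\lambda[z]} .
\end{equation}
This projection commutes with all Fourier multipliers in $t$.

\end{document}
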